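\documentclass[12pt, leqno]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{de}{Definition}
\newtheorem{tw}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lem}[de]{Lemma}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sid}{\operatorname{sid}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cost}{\operatorname{cost}}

\title{On the dichotomy problem and the Wiener--Pitt phenomenon on thin sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We settle Katznelson's dichotomy problem for restriction algebras. Every subset of a discrete Abelian group is either a Sidon set or a set of analyticity, and the Wiener--Pitt phenomenon occurs on every non-Sidon set of frequencies. We also give an example of a compact subset of the circle which is not a Helson set, although all $C^3$ functions operate on its restriction algebra. Such sets exist in every non-discrete locally compact Abelian group.
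\end{abstract}

\section{Introduction}

Let $G$ be a compact Abelian group with dual $\Gamma$, and let $M(G)$ be its measure algebra. Our general reference is [R]. A measure has a \textit{natural spectrum} if its spectrum is the closure of the set of its Fourier coefficients [Z1]. When $G$ is infinite this can fail, even for measures with real coefficients. This is the \textit{Wiener--Pitt phenomenon} (see [WP], [R]).

Ohrysko and Wojciechowski [OW] asked what information about the coefficients rules the phenomenon out. They restricted the \textit{values} of the coefficients, and this line was continued in [OSW1] and [OSW2]. Here we restrict the \textit{frequencies}. For $E\subset\Gamma$ let $B(E)=\{\widehat\mu|_E:\mu\in M(G)\}$, with the quotient norm, and let $\sigma_E(\mu)$ be the spectrum of $\widehat\mu|_E$ in $B(E)$. If $E$ is a Sidon set, that is, $B(E)=\ell^\infty(E)$, then $\sigma_E(\mu)=\overline{\widehat\mu(E)}$ for a trivial reason. Are there any other such sets?

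This question is a form of an old problem of symbolic calculus. Let $E$ be a closed subset of a locally compact Abelian group $\Gamma$, and let $A(E)$ be the algebra of restrictions to $E$ of functions from the Fourier algebra $A(\Gamma)$. The set $E$ is a \textit{Helson set} if $A(E)=C_0(E)$. In discrete groups these are the Sidon sets. A function $F:(-1,1)\to\mathbb C$ \textit{operates} on $A(E)$ if $F\circ f\in A(E)$ for each $f\in A(E)$ with values in $(-1,1)$. We call $E$ a \textit{set of analyticity} if every such $F$ is analytic near $0$. An infinite group is itself a set of analyticity ([K1], [HKKR]). Katznelson's \textit{dichotomy problem}, which dates from about 1960, asks whether every closed set is either a Helson set or a set of analyticity (see [GM] and [GH]).

Katznelson [K2] proved that $E$ is a Helson set if the square root operates. Analyticity was established for sets with a rich arithmetic structure [KK] and for certain random sets [KM], and Bourgain [B2] proved the dichotomy for discrete tensor algebras. In the other direction, Zafran [Z2] and Pisier [P1] showed that the analogous statement for homogeneous Banach algebras is false. Their algebras are not restriction algebras. As far as we know, the problem itself has remained open both in $\Z$ and in $\T$. It turns out that these two cases have opposite answers.

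\begin{tw}\label{main}
Let $E$ be a subset of a discrete Abelian group, or a countable closed subset of a locally compact Abelian group. Then $E$ is either a Helson set or a set of analyticity.
\end{tw}

The same estimate answers the question about spectra.

\begin{tw}\label{wp}
Let $G$ be a compact Abelian group and $E\subset\Gamma$. Then $\sigma_E(\mu)=\overline{\widehat\mu(E)}$ for all $\mu\in M(G)$ if and only if $E$ is a Sidon set. If $E$ is not a Sidon set, there is a measure $\mu$ with real Fourier coefficients such that $\sigma_E(\mu)\not\subset\mathbb R$.
\end{tw}

For uncountable compact sets the dichotomy fails.

\begin{tw}\label{ex}
Every non-discrete locally compact Abelian group contains a compact set $E$ which is not a Helson set and satisfies
\[
\|e^{if}\|_{A(E)}\le C\big(1+\|f\|_{A(E)}^2\big)\quad\text{for all real }f\in A(E).
\]
In particular, every function of class $C^3$ operates on $A(E)$.
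\end{tw}

Thus the dichotomy holds in a group if and only if the group is discrete.

The proof of Theorem \ref{main} has three ingredients. The first is Pisier's arithmetic characterization of Sidon sets. The second is an entropy argument: a bounded number of random points of $G$ cut a union of several quasi-independent sets into cells, each of which, on average, has a large quasi-independent part. The third is the observation that the $2^m$ translations by the subset sums of $m$ suitable points are as good, for exponential moments, as $2^m$ independent translations. The example rests on a different idea. A bounded function of $k$ characters is stored at a random one of about $k$ new frequencies. This makes its norm $O(k)$, and it gives no advantage to the characters.

Section 2 contains the quoted results and three lemmas. In Section 3 we prove the main estimate, which concerns finite sets. Section 4 reduces the study of operating functions to finite sets, and Section 5 contains the proofs of Theorems \ref{main} and \ref{wp}. Theorem \ref{ex} is proved in Section 6, which can be read independently.

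\section{Preparatory lemmas}

In this section and the next, $\Gamma$ is a discrete Abelian group. We write it multiplicatively and regard it as the group of characters of a compact group $G$ with normalized Haar measure. For a function $f$ on a finite set $S\subset\Gamma$ we have
\[
\|f\|_{A(S)}=\min\Big\{\|\mu\|:\ f(\gamma)=\int\gamma\,d\mu\ \text{ for }\gamma\in S\Big\}.
\]
Consequently
\begin{equation}\label{dual}
\Big|\sum_{\gamma\in S}c_\gamma f(\gamma)\Big|\le\|f\|_{A(S)}\Big\|\sum_{\gamma\in S}c_\gamma\gamma\Big\|_\infty .
\end{equation}
The Sidon constant of $S$ is $\sid(S)=\max\{\|f\|_{A(S)}:|f|\le1\}$. In Sections 2 and 3 the letters $c$ and $C$ denote positive absolute constants.

\begin{de}
A finite set $B\subset\Gamma$ is quasi-independent if $\prod_{\gamma\in B}\gamma^{\xi_\gamma}=1$ with $\xi_\gamma\in\{-1,0,1\}$ only when all $\xi_\gamma$ vanish. We write $q(S)$ for the largest size of a quasi-independent subset of $S$, and
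\[
d(S)=\max\{|B|/q(B):\ \emptyset\ne B\subset S\setminus\{1\}\},
\]
with $d(S)=0$ if $S\subset\{1\}$.
\end{de}

Clearly $d(S\cup S')\le d(S)+d(S')$. We quote two results. The first is proved in [P2] and [B1]. The trivial character is covered by the union theorem [D].

\begin{tw}[Pisier]\label{pis}
There is an increasing function $s$, independent of the group, such that $\sid(S)\le s(d(S))$ for all finite sets $S$.
\end{tw}

The second, from [Bl], is needed only for Theorem \ref{wp}.

\begin{tw}[Blei]\label{blei}
Every non-Sidon set contains disjoint finite sets $S_1,S_2,\dots$ whose union is not Sidon and for which, with some constant $K$,
\[
\sum_n\|P_n\|_\infty\le K\Big\|\sum_nP_n\Big\|_\infty
\]
for all finite sequences of polynomials $P_n$ with spectrum in $S_n$.
\end{tw}

Our first lemma uses the method of minimal representations, as in [NR].

\begin{lem}\label{count}
Let $q$ be a positive integer with $q(S)\le q\le|S|$. The number of characters which are products of at most $n$ elements of $S$, with repetitions allowed, is at most
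\[
\Big(\frac{e|S|}{q}\Big)^q\Big(\frac{e(n+q)}{q}\Big)^q .
\]
\end{lem}

\begin{proof}
Order the vectors $a\in\{0,1,\dots\}^S$ first by the sum of their coordinates and then lexicographically. This order is compatible with addition. Represent each product as $\prod\gamma^{a_\gamma}$ with $a$ minimal.

The support of $a$ is quasi-independent. Otherwise it contains disjoint sets $I\ne J$ with equal products, say with $1_J<1_I$, and then $a-1_I+1_J$ is a smaller representation. Hence there are at most $\binom{|S|}{q}\binom{n+q}{q}$ possible vectors $a$.
\end{proof}

The second lemma is the source of the exponential gain. Its step-by-step doubling resembles the induction on the dimension used for Kakeya sets of planes. For $x_1,\dots,x_m\in G$ and $u\in\{0,1\}^m$ we write $x_u=\sum_ju_jx_j$.

\begin{lem}\label{cube}
Let $F_{u,l}$ be real continuous functions on $G$, where $u\in\{0,1\}^m$ and $l$ runs over a finite set. There are $x_1,\dots,x_m\in G$ such that
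\[
\sum_l\log\int\exp\Big(\sum_uF_{u,l}(x+x_u)\Big)dx\le\sum_l\sum_u\log\int\exp F_{u,l}(x)\,dx .
\]
\end{lem}

\begin{proof}
For $m=0$ there is nothing to prove. For $v\in\{0,1\}^{m-1}$ and $y\in G$ put
\[
F^y_{v,l}(x)=F_{(v,0),l}(x)+F_{(v,1),l}(x+y).
\]
The mean over $y$ of $\int\exp F^y_{v,l}$ equals $\int\exp F_{(v,0),l}\cdot\int\exp F_{(v,1),l}$. By Jensen's inequality, the mean of $\sum_{l,v}\log\int\exp F^y_{v,l}$ does not exceed the right-hand side of the asserted inequality. Let $x_m$ be a point $y$ at which this sum is at most its mean, and apply the inductive hypothesis to the functions $F^{x_m}_{v,l}$.
\end{proof}

The third lemma connects quasi-independence with entropy. Let $x$ be uniformly distributed in $G$. Given $x$, let $Z_\gamma\in\{-1,1\}$ be independent signs with means $\re\gamma(x)$. For a finite set $S\subset\Gamma\setminus\{1\}$ put $Z_S=(Z_\gamma)_{\gamma\in S}$ and
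\[
D(S)=|S|\log2-H(Z_S),
\]
where $H$ is the Shannon entropy. The probability that $Z_S=z$ is $\int p_z$, where
\[
p_z(x)=\prod_{\gamma\in S}\frac{1+z_\gamma\re\gamma(x)}2 .
\]
Hence $D(S)=0$ when $S$ is quasi-independent. Also $D\ge0$, and adding one element to $S$ increases $D(S)$ by at most $\log 2<1$.

\begin{lem}\label{inf}
We have $17q(S)\ge|S|/8-D(S)$.
\end{lem}

\begin{proof}
Assume $S\ne\emptyset$ and write $q=q(S)$. A sign with mean $u$ has entropy at most $\log2-u^2/2$, and $\int(\re\gamma)^2\ge1/2$. So the mutual information satisfies
\[
I(x;Z_S)\ge|S|/4-D(S).
\]
On the other hand, the spectrum of $p_z$ consists of quotients of two products of subsets of $S$. By Lemma \ref{count} it has at most $L=(2e|S|/q)^{4q}$ elements. Since $p_z\ge0$, it follows that $p_z\le L\int p_z$. Therefore
\[
I(x;Z_S)\le\log L\le4q\Big(\frac{|S|}{32q}+\log64\Big)\le\frac{|S|}8+17q.\qedhere
\]
\end{proof}

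\section{The case of finite sets}

For a partition $\Pi$ of a finite set $S\subset\Gamma\setminus\{1\}$ define
\[
L_S(\Pi)=D(S)-\sum_{a\in\Pi}D(a).
\]
This is the relative entropy of the law of $Z_S$ with respect to the product of the laws of the blocks $Z_a$, $a\in\Pi$. It is therefore non-negative, and it does not increase when $\Pi$ is restricted to a subset of $S$. For the common refinement of two partitions we get
\begin{equation}\label{join}
L_S(\Pi\vee\Pi')=L_S(\Pi)+\sum_{a\in\Pi}L_a(\Pi'|_a)\le L_S(\Pi)+|\Pi|\,L_S(\Pi').
\end{equation}

We fix $t=1200$, $\sigma=t\,s(t)$ and an integer $M>8\pi\sigma$. Divide $\T$ into $M$ equal half-open arcs. For $y\in G$ and $\omega\in\T$ let $\Pi_{y,\omega}$ be the partition of characters according to the arc containing $\omega\gamma(y)$. Below, $(y,\omega)$ is uniformly distributed in $G\times\T$.

The next lemma says that such a partition removes a fixed part of $D(S)$. To prove it we write an arbitrary point as the difference of two uniformly distributed points, as in the self-correction method of [BLR].

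\begin{lem}\label{self}
If $S$ is a union of $t$ quasi-independent sets, then
\[
D(S)\le C\,\E L_S(\Pi_{y,\omega})+|S|/32 .
\]
\end{lem}

\begin{proof}
Choose $\iota:S\to\{1,\dots,t\}$ with quasi-independent level sets. Since $d(S)\le t$, Theorem \ref{pis} gives $\iota(\gamma)=\int\gamma\,d\mu$ with $\|\mu\|\le\sigma$.

Let $n=\lceil512\sigma^2\rceil$. By sampling $n$ independent points from $|\mu|/\|\mu\|$ (Maurey's argument) we find $z_1,\dots,z_n\in G$ and numbers $c_l$ with $\sum|c_l|\le\sigma$ such that $g(\gamma)=\sum_lc_l\gamma(z_l)$ satisfies
\[
\sum_{\gamma\in S}|\iota(\gamma)-g(\gamma)|^2\le\sigma^2|S|/n.
\]
Thus the set $R=\{\gamma\in S:|\iota(\gamma)-g(\gamma)|>1/4\}$ has at most $|S|/32$ elements.

Put $z_0=0$ and $\Pi=\bigvee_{l=0}^n\Pi_{y+z_l,\omega}$. On a cell $a$ of $\Pi$ each $\gamma(z_l)$ varies by at most $4\pi/M$, so $g$ varies by less than $1/2$. Hence $\iota$ is constant on $a\setminus R$. This set is therefore quasi-independent, and $D(a)\le|a\cap R|$. By (\ref{join}),
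\[
D(S)\le L_S(\Pi)+|R|\le M^n\sum_{l=0}^nL_S(\Pi_{y+z_l,\omega})+|S|/32 .
\]
Each pair $(y+z_l,\omega)$ is uniformly distributed, so it remains to take expectations.
\end{proof}

Given pairs $(y_j,\omega_j)$ and $\eta>0$, call $\gamma$ \textit{safe} if all the numbers $\omega_j\gamma(y_j)$ are at distance at least $\eta$ from the endpoints of the arcs.

\begin{prop}\label{merge}
There are absolute constants $k\in\mathbb N$ and $\eta>0$ with the following property. Let $T$ be a union of $t$ quasi-independent sets, let $(y_j,\omega_j)$, $j\le k$, be independent, and let $\Pi$ be the partition of $T$ induced by $\bigvee_j\Pi_{y_j,\omega_j}$. Then
\[
\E\sum_{a\in\Pi}q(\{\gamma\in a:\gamma\text{ is safe}\})\ge|T|/300 .
\]
\end{prop}

\begin{proof}
Let $D_j$ be the expectation of $\sum_aD(a)$, summed over the cells given by the first $j$ pairs. This sequence is non-increasing, and $D_0\le|T|$. Lemma \ref{self}, applied to each cell, gives
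\[
D_j\le C(D_j-D_{j+1})+|T|/32 .
\]
Averaging over $j<k$ we get $D_k\le C|T|/k+|T|/32$, which is at most $|T|/16$ for $k\ge32C$. By Lemma \ref{inf},
\[
\E\sum_{a\in\Pi}q(a)\ge|T|/272.
\]
Each $\omega_j\gamma(y_j)$ is uniformly distributed on $\T$. So for small $\eta$ the expected number of unsafe elements is at most $(1/272-1/300)|T|$. Deleting an element lowers $q$ by at most one.
\end{proof}

We can now prove the main estimate.

\begin{tw}\label{fin}
There are absolute constants $c,C>0$ such that, if $R\ge1$ and $S$ is a finite set with $d(S)\ge e^{CR}$, then there is a real function $f$ on $S$ with
\[
\|f\|_{A(S)}\le1\quad\text{and}\quad\|e^{iRf}\|_{A(S)}\ge ce^{cR}.
\]
\end{tw}

\begin{proof}
By rescaling it suffices to show the following. If $r$ is a positive integer and $d(S)\ge2t^r$, then there is a real $f$ with $\|f\|_{A(S)}\le Cr$ and $\|e^{if}\|_{A(S)}\ge c\,2^{r/2}/\sqrt r$.

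\smallskip
\textit{Step 1: quasi-independent cells.}
Choose $B\subset S\setminus\{1\}$ with $|B|/q(B)=d(S)$, and put $q=q(B)$. Every subset of $B$ with at least $|B|/2$ elements contains a quasi-independent set of size $\lceil q/2\rceil$. Since $|B|\ge2t^rq$, we can extract $t^r$ disjoint sets of this kind. Their union $S_0$ satisfies
\[
t^rq/2\le|S_0|\le t^rq,\qquad q(S_0)\le q .
\]

We choose pairs $(y,\omega)$ in $r$ rounds, $k$ pairs in each. After round $i$ we shall have $t^{r-i}$ disjoint subsets of $S_0$, of total size at least $300^{-i}|S_0|$. They will consist of safe elements, and each of them will meet every cell of the current partition in a quasi-independent set. This holds for $i=0$.

To perform a round, divide the current subsets into groups of $t$. The union of a group meets a current cell in a set $T$ to which Proposition \ref{merge} applies. Use the same $k$ random pairs for all these sets $T$, and in each new cell of each $T$ keep a largest quasi-independent set of safe elements. By linearity of expectation, some choice of the pairs keeps at least $1/300$ of the elements. The elements kept from one group form one new subset.

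After $r$ rounds a single set $Q$ is left, and
\begin{equation}\label{N}
N:=|Q|\ge4^rq/2 .
\end{equation}
For each of the $M$ arcs fix a real $\beta\in A(\T)$ which equals the indicator of the arc at all points at distance at least $\eta$ from its endpoints. List the functions $\gamma\mapsto\beta(\omega\gamma(y))$, for all arcs and all chosen pairs, as $b_1,\dots,b_m$. Then $m=rkM$ and $\|b_j\|_{A(S)}\le C$. For $\gamma\in Q$ the vector $u(\gamma)=(b_j(\gamma))_j$ lies in $\{0,1\}^m$ and determines the cell of $\gamma$. So each set $Q_u=\{\gamma\in Q:u(\gamma)=u\}$ is quasi-independent.

\smallskip
\textit{Step 2: a flat polynomial.}
Put $n=rq$, $\lambda=\sqrt{n/N}$ and
\[
F_{u,l}=\lambda\sum_{\gamma\in Q_u}\re(i^l\gamma),\qquad l=0,1,2,3.
\]
For $|v|\le1$ we have $e^{\lambda v}\le\cosh\lambda+v\sinh\lambda$. Quasi-independence therefore gives
\[
\int\exp F_{u,l}\le(\cosh\lambda)^{|Q_u|}\le e^{\lambda^2|Q_u|/2}.
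\]
Take $x_1,\dots,x_m$ from Lemma \ref{cube} and define
\[
P=\sum_{\gamma\in Q}\gamma(x_{u(\gamma)})\,\gamma .
\]
The four numbers $\log\int\exp(\lambda\re(i^lP))$ have sum at most $2\lambda^2N=2n$. They are non-negative because $\int P=0$. Hence $\int e^{\lambda|P|/2}\le4e^{2n}$. The inequality $v^{2n}\le(2n)^{2n}e^v$ for $v\ge 0$ now gives $\|P\|_{2n}\le8e\sqrt{nN}$.

By Lemma \ref{count}, applied to $S_0$, the spectrum of $P^n$ has at most $(e^2t^r(r+1))^q\le(2e^2t)^n$ elements. By the Cauchy--Schwarz inequality $\|P^n\|_\infty\le(2e^2t)^{n/2}\|P^n\|_2$. Together with (\ref{N}) this yields
\begin{equation}\label{flat}
\|P\|_\infty\le C\sqrt{rqN}\le C'\sqrt r\,2^{-r}N .
\end{equation}

\smallskip
\textit{Step 3: the exponential.}
Choose a smooth real function $\theta$ on $\T$ with $\theta(\bar z)=-\theta(z)$ and $\theta(e^{i\tau})=\tau$ for $|\tau|\le\pi-\delta$. The number
\[
\rho=\frac1{2\pi}\int_{-\pi}^{\pi}e^{i\tau-i\theta(e^{i\tau})}\,d\tau
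\]
is real. We fix $\delta$ so small that $2^{-1/(2kM)}\le\rho\le1$. If $\alpha$ is uniformly distributed in $[0,2\pi)$, then
\[
\E\exp\big(-i\alpha-i\theta(e^{-i\alpha}z)\big)=\rho\bar z\quad\text{for }z\in\T.
\]
Take independent copies $\alpha_1,\dots,\alpha_m$ of $\alpha$ and put
\[
f(\gamma)=-\sum_{j=1}^mb_j(\gamma)\big(\alpha_j+\theta(e^{-i\alpha_j}\gamma(x_j))\big).
\]
This function is real and $\|f\|_{A(S)}\le Cr$. For $\gamma\in Q_u$ we have $\E e^{if(\gamma)}=\rho^{\sum u_j}\,\overline{\gamma(x_u)}$. By (\ref{dual}),
\[
\|P\|_\infty\,\E\|e^{if}\|_{A(S)}\ge\Big|\sum_{\gamma\in Q}\gamma(x_{u(\gamma)})\,\E e^{if(\gamma)}\Big|\ge\rho^mN\ge2^{-r/2}N .
\]
In view of (\ref{flat}), some choice of the $\alpha_j$ gives the required $f$.
\end{proof}

\section{Reduction to the case of finite sets}

Now let $\Gamma$ be a locally compact Abelian group. For finite $S\subset\Gamma$ the norm of $A(S)$ does not change when $\Gamma$ is made discrete. Indeed, the dual norm is the supremum norm of a trigonometric polynomial, which is the same on a group and on its Bohr compactification. So Theorem \ref{fin} applies to $S$.

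Call a set \textit{thick} if $d$ is unbounded on its finite subsets. By Theorem \ref{pis}, a set is thick if its finite subsets have unbounded Sidon constants. The following lemma, and its use in the next section, follow the classical scheme of [K1] and [HKKR].

\begin{lem}\label{loc}
Let $E$ be a thick closed set, and let $F$ operate on $A(E)$. There are a thick set $E'\subset E$ and numbers $0<\delta<1$ and $K$ such that $\|F\circ f\|_{A(S)}\le K$ for all finite $S\subset E'$ and all real $f$ with $\|f\|_{A(S)}\le\delta$.
\end{lem}

\begin{proof}
Since $d$ is subadditive and $\Gamma\cup\{\infty\}$ is compact, there is a point $p\in\Gamma\cup\{\infty\}$ such that $E\cap U\setminus\{p\}$ is thick for every neighbourhood $U$ of $p$.

For each finite $S\subset\Gamma\setminus\{p\}$ there is a real $v\in A(\Gamma)$ with $\|v\|\le6$ which equals $1$ on $S$ and vanishes near $p$. To see this, take $v=v_1(1-v_2)$ with real $v_1,v_2$ of norm at most $2$. Here $v_1$ has compact support and equals $1$ on $S$. The function $v_2$ vanishes on $S$ and equals $1$ near $p$, or $v_2=0$ if $p=\infty$. Such functions exist by [R, Section 2.6].

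Suppose the lemma is false. We construct finite sets $S_n\subset E\setminus\{p\}$ and real $f_n\in A(\Gamma)$, vanishing near $p$, such that
\[
\|f_n\|\le2^{-n-1},\qquad\|F\circ f_n\|_{A(S_n)}>n,\qquad f_n=0\text{ on }S_j\text{ for }j\ne n .
\]
At step $n$ choose a neighbourhood $U$ of $p$ on which the earlier $f_j$ vanish, and a real $w\in A(\Gamma)+\mathbb C1$ which equals $1$ on $U$ and $0$ on the earlier $S_j$. By our supposition there are a finite $S_n\subset E\cap U\setminus\{p\}$ and a real $g\in A(\Gamma)$ of arbitrarily small norm with $\|F\circ g\|_{A(S_n)}>n$. Put $f_n=wvg$, where $v$ is chosen for $S_n$.

The sum $f=\sum f_n$ is real, has norm at most $1/2$, and equals $f_n$ on $S_n$. So $F\circ f\notin A(E)$, a contradiction.
\end{proof}

\section{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $E$ is not a Helson set. All measures on $E$ are discrete. So, by duality, the Sidon constants of the finite subsets of $E$ are unbounded, and $E$ is thick. Let $F$ operate on $A(E)$, and take $E'$, $\delta$ and $K$ from Lemma \ref{loc}.

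We first show that $F$ is continuous on $[-\delta/2,\delta/2]$. By Theorem \ref{fin} the finite subsets of $E'$ have unbounded Sidon constants. A function bounded by $1$ is a linear combination of indicators with coefficients of total modulus at most $4$. Hence there are finite sets $B\subset S\subset E'$ with $L=\|1_B\|_{A(S)}$ as large as we like. Apply the lemma to the constant $a$ and to $a+h1_B$. This gives
\[
|F(a+h)-F(a)|\le2K/L\quad\text{for }|a|\le\delta/2,\ |h|\le\delta/(2L),
\]
and continuity follows.

Now put $\Phi(u)=F(\frac\delta3\sin u)$. If $S\subset E'$ is finite and $f$ is real with $\|f\|_{A(S)}\le1$, then $\|\sin(f+a)\|_{A(S)}\le e$ for all real $a$. Hence
\[
|\widehat\Phi(n)|\,\|e^{inf}\|_{A(S)}=\Big\|\frac1{2\pi}\int_0^{2\pi}\Phi(f+a)e^{-ina}\,da\Big\|_{A(S)}\le K .
\]
Choose $S$ and $\pm f$ by Theorem \ref{fin} with $R=|n|$. We obtain $|\widehat\Phi(n)|\le Kc^{-1}e^{-c|n|}$ for $n\ne0$. So $\Phi$ is analytic, and $F$ is analytic near $0$.
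\end{proof}

\begin{proof}[Proof of Theorem \ref{wp}]
If $E$ is a Sidon set, then $B(E)=\ell^\infty(E)$ and all spectra are natural.

Otherwise take the sets $S_n$ from Theorem \ref{blei}. Their union is not Sidon, so $\sid(S_n)$ is unbounded, and hence so is $d(S_n)$. After passing to a subsequence, Theorem \ref{fin} gives real functions $f_n$ on $S_n$ with
\[
\|f_n\|_{A(S_n)}\le1,\qquad\|e^{inf_n}\|_{A(S_n)}\ge ce^{cn}.
\]
By (\ref{dual}) and Theorem \ref{blei}, the functional $\sum c_\gamma\gamma\mapsto\sum_n\sum_{\gamma\in S_n}c_\gamma f_n(\gamma)$ is bounded on polynomials with spectrum in $\bigcup S_n$. The Hahn--Banach theorem gives $\mu\in M(G)$ with $\widehat\mu=f_n$ on each $S_n$. Replacing $\mu$ by its Hermitian part, we may assume that $\widehat\mu$ is real.

Now $\|e^{in\widehat\mu}\|_{B(E)}\ge ce^{cn}$ for all $n\ge1$. So $e^{i\widehat\mu}$ has spectral radius greater than $1$ in $B(E)$, and $\sigma_E(\mu)$ contains a non-real number.
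\end{proof}

\section{The Example}

Let $X$ be a compact metrizable Abelian group whose dual is not of bounded order. The main case is $X=\T$. We write $\widehat X$ multiplicatively. For each $n$ there is a sequence of continuous homomorphisms $\chi_\nu:X\to\T^n$ such that
\begin{equation}\label{equi}
\chi_\nu^{\,b}\to\infty\text{ in }\widehat X\quad\text{for every }b\in\Z^n\setminus\{0\}.
\end{equation}
Indeed, for any $J$ and any finite subset of $\widehat X$ there is a character whose powers with exponents $\pm1,\dots,\pm J$ avoid that set. One takes a high power of a character of infinite order or, if there is none, a character of large order. We choose the coordinates of $\chi_\nu$ successively in this way. By (\ref{equi}), the distribution of $(x,\chi_\nu(x))$ tends to the Haar measure of $X\times\T^n$.

We need a measure of the complexity of a bounded function on $X$. Tori carry the metric $\max_j|z_j-z_j'|$.

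\begin{de}
A test is a function $\psi=\Psi\circ\pi$ on $X$, given together with the following data:
\begin{enumerate}
\item an integer $m\ge1$ and a subgroup $\Lambda\subset\Z^m$;
\item a function $\Psi$ on $\T^m$ with spectrum in $\Lambda$, with $|\Psi|\le1$ and with Lipschitz constant at most $2^m$;
\item a continuous homomorphism $\pi:X\to\T^m/\Lambda^\perp$.
\end{enumerate}
Its cost is $m+\rk\Lambda$. It is real if $\Psi$ is real. For $Q\in C(X)$ we put
\[
\|Q\|_*=\sup_\psi\frac{|\int\psi Q|}{\cost(\psi)} .
\]
\end{de}

Adding a dummy variable, on which $\Lambda$ has zero component, doubles the permitted Lipschitz constant and raises the cost by one. Characters are tests of cost $2$, so
\begin{equation}\label{pm}
\|\widehat Q\|_\infty\le2\|Q\|_* .
\end{equation}

The next lemma is the basic step of the construction. It expresses a test by a function of small Fourier norm, up to a small remainder, and it does so without increasing $\|\cdot\|_*$.

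\begin{lem}\label{enc}
Let $\varepsilon=2^{-8}$, and let $h$ be a real test of cost $k$. There are uniformly bounded continuous functions $\kappa_\nu\ge0$, functions $g_\nu\in A(X)$ and real tests $h_\nu$ such that:
\begin{enumerate}
\item $\int Q\kappa_\nu\to\int Q$ for every $Q\in C(X)$;
\item $\|g_\nu\|_{A(X)}\le72k$, $\cost(h_\nu)\le64k$, and $h=g_\nu+\varepsilon h_\nu$ on $\supp\kappa_\nu$;
\item $\limsup_\nu\|Q\kappa_\nu\|_*\le\|Q\|_*$ for every $Q\in C(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $n=24k$. Let $\varphi$ be the trapezoid on $\T$ which equals $1$ for $|\arg z|\le\pi/(2n)$ and $0$ for $|\arg z|\ge\pi/n$. Then $\|\varphi\|_{A(\T)}\le3$, and $\varphi$ is $n$-Lipschitz. Let $\varphi_1,\dots,\varphi_n$ be its translates by the $n$th roots of unity, and let $\alpha_i$ be a continuous probability density supported in $\{\varphi_i=1\}$.

For $u\in[-1,1]$ let $K(u,\cdot)$ be the probability density on $\T$ proportional to $(\varepsilon-|u-\re z|)_+$. The normalizing integral is at least $\varepsilon^2/(4\pi)$. So $K$ is continuous and
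\begin{equation}\label{lip}
\|K(u,\cdot)-K(u',\cdot)\|_1\le8\pi\varepsilon^{-2}|u-u'|\le2^{21}|u-u'| .
\end{equation}
For $z=(z_0,\dots,z_n)\in\T^{n+1}$ define
\[
\kappa(x,z)=\frac1n\sum_{i=1}^n\alpha_i(z_0)K(h(x),z_i),\qquad g(z)=\sum_{i=1}^n\varphi_i(z_0)\re z_i .
\]
Thus $z_0$ selects an index $i$, and $z_i$ stores an approximate value of $h(x)$. The function $g$ is a version of the addressing function of Boolean complexity theory.

Take $\chi_\nu:X\to\T^{n+1}$ as in (\ref{equi}), and put $\kappa_\nu(x)=\kappa(x,\chi_\nu(x))$ and $g_\nu=g\circ\chi_\nu$. Let $h_\nu$ be the function $(h-g_\nu)/\varepsilon$ truncated to $[-1,1]$.

Property 1 follows from $\int\kappa(x,z)\,dz=1$. Next, $\|g_\nu\|_{A(X)}\le3n$, and $|h-g_\nu|\le\varepsilon$ on $\supp\kappa_\nu$. The Lipschitz constant of $g$ is at most $2n+1\le2^{n+1}$. Using the variables of $h$, those of $g$ and eight dummy variables, we make $h_\nu$ a test of cost at most $k+2(n+1)+8\le64k$. This proves property 2.

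Suppose that property 3 fails. Then, along a subsequence, there are tests $\psi_\nu=\Psi_\nu\circ\pi_\nu$ and a number $\eta>0$ with
\begin{equation}\label{bad}
\Big|\int\psi_\nu Q\kappa_\nu\Big|\ge(\|Q\|_*+\eta)\cost(\psi_\nu).
\end{equation}
The left-hand side is bounded. We may therefore assume that $m$ and $r=\rk\Lambda_\nu$ do not depend on $\nu$. We may also assume that $\Psi_\nu\to\Psi$ uniformly and that $1_{\Lambda_\nu}\to1_\Lambda$ pointwise. The group $\Lambda$ contains the spectrum of $\Psi$. It is finitely generated, so $\Lambda\subset\Lambda_\nu$ for large $\nu$. In particular $\rk\Lambda\le r$, and $\pi_\nu$ may be regarded as a homomorphism into $Y=\T^m/\Lambda^\perp$.

The Fourier transform of the distribution of $(x,\pi_\nu(x),\chi_\nu(x))$ is the indicator of a subgroup. So, along a further subsequence, these distributions converge to the Haar measure of a closed subgroup $X^*\subset X\times Y\times\T^{n+1}$. This subgroup projects onto $X\times\T^{n+1}$. The integrals in (\ref{bad}) tend to $\frac1n\sum_{i=1}^nI_i$, where
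\[
I_i=\int_{X^*}\Psi(y)\,Q(x)\,\alpha_i(z_0)\,K(h(x),z_i).
\]

Let $W$ be the group of those $a\in\Lambda$ for which
\[
y^a=\gamma_a(x)\,z^{b(a)}\quad\text{on }X^*,
\]
with some $\gamma_a\in\widehat X$ and $b(a)\in\Z^{n+1}$. These are unique, and $a\mapsto(\gamma_a,b(a))$ is a homomorphism. For $0\le i\le n$ put
\[
W_i=\{a\in W:\ b_j(a)=0\text{ for }j\notin\{0,i\}\}.
\]
Let $\ell$ be the number of indices $i\ge1$ with $W_i\ne W_0$. Choose one element of $W_i\setminus W_0$ for each of them. These elements are linearly independent modulo $W_0$. Hence
\begin{equation}\label{rank}
\rk W_0\le r-\ell,\qquad\rk W_i\le r-\ell+1 .
\end{equation}

Fix $i\ge1$. The conditional expectation of $\Psi(y)$ given $(x,z_0,z_i)$ is $\Psi_i(y)$, where $\Psi_i$ is the part of $\Psi$ with spectrum in $W_i$. In other words, $\Psi_i$ is the average of the translates of $\Psi$ by $W_i^\perp$. On $X^*$ the class of $y$ in $\T^m/W_i^\perp$ equals $\pi_i'(x)\tau_i(z_0,z_i)$. Here $\pi'_i$ and $\tau_i$ are the homomorphisms dual to $a\mapsto\gamma_a$ and $a\mapsto(b_0(a),b_i(a))$ on $W_i$. Therefore $I_i=\int_X\psi_i'Q$, where $\psi_i'(x)=\Theta_i(\pi'_i(x),h(x))$ and
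\[
\Theta_i(w,u)=\iint\Psi_i\big(w\,\tau_i(z_0,z_i)\big)\,\alpha_i(z_0)\,K(u,z_i)\,dz_0\,dz_i .
\]

For fixed $u$, the function $\Theta_i(\cdot,u)$ is an average of translates of $\Psi$. So it is bounded by $1$ and is $2^m$-Lipschitz on $\T^m$. By (\ref{lip}), $\Theta_i$ is $2^{21}$-Lipschitz in $u$. Adjoining the variables of $h$ and $21$ dummy variables, we see from (\ref{rank}) that $\psi_i'$ is a test of cost at most $m+r-\ell+k+22$.

If $W_i=W_0$, then $\tau_i$ does not depend on $z_i$, and so $\Theta_i$ does not depend on $u$. In this case $\psi_i'$ is a test of cost at most $m+r-\ell$. Altogether
\[
\Big|\frac1n\sum_{i=1}^nI_i\Big|\le\|Q\|_*\Big(m+r-\ell+\frac\ell n(k+22)\Big)\le\|Q\|_*(m+r).
\]
This contradicts (\ref{bad}).
\end{proof}

\begin{lem}\label{uni}
For $P\in C(X)$ and $\eta>0$ there is a continuous unimodular function $\phi$ with $\|\phi P\|_*<\eta$.
\end{lem}

\begin{proof}
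The Fourier coefficients of $e^{i\re z}$ are bounded in modulus by some $a<1$. So $\Phi(z)=\prod_{j\le n}e^{i\re z_j}$ belongs to $A(\T^n)$ and has coefficients bounded by $a^n$. Approximating $\Phi$ in $A(\T^n)$ and $P$ in $L^1(X)$ by polynomials, we obtain from (\ref{equi})
\[
\limsup_\nu\big\|\big((\Phi\circ\chi_\nu)P\big)^{\wedge}\big\|_\infty\le a^n\|P\|_1 .
\]
Thus $\|\widehat{\phi P}\|_\infty$ can be made arbitrarily small.

Tests of cost greater than $2\|P\|_1/\eta$ contribute at most $\eta/2$ to the supremum defining $\|\phi P\|_*$. For the remaining tests $m$ is bounded. Using Fej\'er means of $\Psi$, we can approximate them uniformly, to any fixed accuracy, by polynomials with uniformly bounded norms in $A(X)$. So their contribution is small when $\|\widehat{\phi P}\|_\infty$ is small.
\end{proof}

\begin{prop}\label{set}
Every non-empty open subset of $X$ contains a compact non-Helson set $E$ such that
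\begin{equation}\label{lin}
\|p(\gamma_1,\dots,\gamma_n)\|_{A(E)}\le C(n+1)\|p\|_\infty
\end{equation}
for all $n\ge0$, all $\gamma_1,\dots,\gamma_n\in\widehat X$ and all trigonometric polynomials $p$ on $\T^n$ of degree at most one in each variable.
\end{prop}

\begin{proof}
If $n\ge1$ and $p$ is real with $|p|\le1$, then $p$ is $(\pi n/2)$-Lipschitz by Bernstein's inequality. So $p(\gamma_1,\dots,\gamma_n)$ is a real test of cost $2n$. We start with the countable list of these tests in which $p$ has coefficients in $\mathbb Q+i\mathbb Q$. Each step of the construction treats one test and adds one test to the list. We arrange that every listed test is eventually treated.

Let $P_0$ be a continuous probability density supported in the given open set. Suppose that $P_j\ge0$ and unimodular functions $\phi_l$, $l<j$, have been constructed, with $\|\phi_lP_j\|_*<2^{-l}$. By Lemma \ref{uni} choose $\phi_j$ with $\|\phi_jP_j\|_*<2^{-j}$. Apply Lemma \ref{enc} to the next test $h$, and put $P_{j+1}=P_j\kappa_\nu$. We take $\nu$ so large that
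\[
\|\phi_lP_{j+1}\|_*<2^{-l}\quad(l\le j),\qquad\Big|\int P_{j+1}-\int P_j\Big|\le2^{-j-2}.
\]
We then add $h_\nu$ to the list.

Let $\mu$ be a weak-star cluster point of $(P_j)$, and put $E=\bigcap_j\supp P_j$. The measure $\mu$ is supported in $E$, and $\|\phi_l\mu\|=\|\mu\|\ge1/2$. By (\ref{pm}), $\|\widehat{\phi_l\mu}\|_\infty\le2^{1-l}$. So $E$ is not a Helson set.

Every listed test $h$ of cost $k$ coincides on $E$ with $g+\varepsilon h'$, where $\|g\|_{A(X)}\le72k$ and $h'$ is a listed test of cost at most $64k$. Since $64\varepsilon=1/4$, iteration gives a series which converges in $A(X)$ and equals $h$ on $E$. Hence
\[
\|h\|_{A(E)}\le72k\sum_{j\ge0}4^{-j}=96k .
\]
Now (\ref{lin}) follows by approximating the coefficients of $p$ and splitting $p$ into its real and imaginary parts.
\end{proof}

For groups of prime exponent the same construction works without remainders.

\begin{prop}\label{tors}
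For every prime $\mathsf p$, the group $X=(\Z/\mathsf p\Z)^{\mathbb N}$ contains a compact non-Helson set $E$ satisfying (\ref{lin}), with $C$ depending on $\mathsf p$.
\end{prop}

\begin{proof}
Now a test of cost $1+r$ is a function bounded by $1$ whose spectrum lies in a subspace of $\widehat X$ of dimension $r$. Define $\|\cdot\|_*$ as before, for locally constant functions. Inequality (\ref{pm}) remains true. So does Lemma \ref{uni}: take $\phi=\exp(2\pi i\sum_jx_{2j}x_{2j+1}/\mathsf p)$, with a long sum over coordinates on which $P$ does not depend.

Let $h$ be a test of cost $k$ with values in $\{0,1\}$, and choose $n=\mathsf p^s$ with $k\le n\le\mathsf pk$. Take $s+n$ coordinates not used so far. Read the first $s$ as an index $a\in\{1,\dots,n\}$, and call the others $z_1,\dots,z_n$. Put
\[
\kappa=\mathsf p\,1_{\{z_a=h\}},\qquad g=\sum_i1_{\{a=i\}}1_{\{z_i=1\}} .
\]
Then $h=g$ on $\supp\kappa$ and $\|g\|_{A(X)}\le n$.

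Let $Q$ be independent of the new coordinates. Then $\int Q\kappa=\int Q$. Consider a test $\psi$ with spectrum in a subspace $V$ of dimension $r$. Let $W_0\subset V$ consist of the characters involving no $z_j$, and let $W_i\subset V$ consist of those involving no $z_j$ with $j\ne i$. Then (\ref{rank}) holds for dimensions. Fix $a=i$ in $\psi$, average over the $z_j$ with $j\ne i$, and substitute $z_i=h$. The result is a test of cost at most $1+r-\ell+k$, and of cost at most $1+r-\ell$ if $W_i=W_0$. Averaging over $i$ gives $\|Q\kappa\|_*\le\|Q\|_*$.

Now run the construction of Proposition \ref{set}, with $P_0=1$, through all tests with values in $\{0,1\}$. It gives a non-Helson set $E$ with $\|h\|_{A(E)}\le\mathsf p\cost(h)$ for each of them. A function of finitely many characters which is bounded by $1$ is a combination of indicator functions of the same characters, with coefficients of total modulus at most $4$. This gives (\ref{lin}).
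\end{proof}

\begin{proof}[Proof of Theorem \ref{ex}]
Let $E\subset X$ satisfy (\ref{lin}), let $f\in A(E)$ be real, and let $R=1+\|f\|_{A(E)}$. There is a random pair $(\omega,\gamma)$ taking countably many values, with $|\omega|\le1$ and $\gamma\in\widehat X$, such that $f=R\,\E\re(\omega\gamma)$ on $E$. Take independent copies $(\omega_j,\gamma_j)$, and an independent Poisson variable $N$ with mean $R^2$. Then
\[
e^{if}=\E\prod_{j=1}^N\Big(1+\frac iR\re(\omega_j\gamma_j)\Big)\quad\text{on }E .
\]
The product is a polynomial in $\gamma_1,\dots,\gamma_N$ of the kind allowed in (\ref{lin}), and its supremum norm is at most $(1+R^{-2})^N$. Therefore
\[
\|e^{if}\|_{A(E)}\le C\,\E\big[(N+1)(1+R^{-2})^N\big]=Ce(R^2+2).
\]

If $F\in C^3(\mathbb R)$ has compact support, then $\int|\widehat F(\xi)|(1+\xi^2)\,d\xi<\infty$ by Plancherel's theorem. Fourier inversion then gives $F\circ f\in A(E)$. Since the range of $f$ is compact, every $C^3$ function operates.

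It remains to pass to a general non-discrete group. By the structure theory [R, Chapter 2], such a group has a closed subgroup which is either isomorphic to $\mathbb R$ or infinite, compact and metrizable. Passing to a closed subgroup containing $E$ does not change $A(E)$.

For $\mathbb R$ we apply Proposition \ref{set} to a short arc of $\T$ and use the local isomorphism of $A(\T)$ and $A(\mathbb R)$ [R, Section 2.7]. For a compact metrizable group, Proposition \ref{set} applies unless the dual has bounded order. In that case the group is an infinite product of cyclic groups of bounded order. It then contains some $(\Z/\mathsf p\Z)^{\mathbb N}$, and we use Proposition \ref{tors}.
\end{proof}

\section{Final remarks}

\begin{enumerate}
\item The proof of Theorem \ref{main} uses only that the finite subsets of $E$ have unbounded Sidon constants. Every closed set with this property is therefore a set of analyticity. It follows that the sets of Theorem \ref{ex} become Sidon sets when the group is made discrete.
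\item The growth in Theorem \ref{fin} is optimal up to the constant $c$, because $\|e^{iRf}\|\le e^R$ whenever $\|f\|\le1$.
\item We do not know how far the smoothness in Theorem \ref{ex} can be lowered. By [K2] the square root cannot operate. Lipschitz functions operate on Pisier's algebra [P1], and it would be interesting to decide whether they can all operate on $A(E)$ for a non-Helson set $E$.
\item We do not know whether the measure in Theorem \ref{wp} can always be chosen with Fourier coefficients tending to $0$. This would extend the results of [Z1] to all non-Sidon sets.
\item Wiener--Pitt sets in the sense of [OW] can be defined relative to a set of frequencies $E$. Call a compact set $K\subset\mathbb C$ a Wiener--Pitt set for $E$ if $\widehat\mu(E)\subset K$ implies $\sigma_E(\mu)=\overline{\widehat\mu(E)}$. Theorem \ref{wp} says that a segment has this property exactly when $E$ is a Sidon set.
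\end{enumerate}

\end{document}
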